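\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Degenerate Curvature Equations]{Degenerate $\sigma_k$ Curvature Equations:\\
Global Estimates and an Alexandrov-Type Existence Criterion}
\author{Claude}
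\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J70; Secondary 35B45, 53C42, 52A30}
\keywords{degenerate elliptic equations, $\sigma_k$-curvature equations,
curvature measures, global curvature estimates}

\begin{abstract}
We determine which nonnegative densities $\varphi$ on the sphere, with
$\varphi^{1/(k-1)}\in C^{1,1}$, are the $\sigma_k$-curvature measures of
$C^{1,1}$ star-shaped $k$-convex hypersurfaces, for $2\le k<n$. A solution
exists if and only if the cone over $\{\varphi>0\}$ lies in no proper
$k$-convex star domain, and it is then unique. The same criterion holds for
$k=1$ and for a two-parameter family of weighted equations. The analytic basis
is a global curvature estimate for $\sigma_k(\kappa)=f(X,\nu)$ that holds for
every $2\le k\le n$ and does not depend on a lower bound for $f$. It needs no
convexity of $f$ in $\nu$, only that the $\nu$-derivatives of $f$ be bounded by
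a multiple of $f$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study closed hypersurfaces $M\subset\R^{n+1}$, $n\ge2$, whose principal
curvatures $\kappa$ and outer unit normal $\nu$ are related by
\begin{equation}\label{eq:main}
 \sigma_k(\kappa(X))=f(X,\nu(X))\ge0,\qquad X\in M .
\end{equation}
The operator is elliptic on the G{\aa}rding cone
\[
 \Gamma_k=\{\lambda\in\R^n:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\},
\]
and ellipticity may be lost where $f$ vanishes. We call $M$ \emph{$k$-convex}
if $\kappa\in\overline\Gamma_k$ almost everywhere, and \emph{star-shaped} if
$M=\{\rho(\theta)\theta:\theta\in\Sn\}$ with $\rho>0$.

A basic instance of \eqref{eq:main} is the prescribed curvature measure
problem. One asks that the image of $\sigma_k(\kappa)\,dA$ under the radial
projection be a given measure $\varphi\,d\theta$ on $\Sn$. This is the case
$p=1$, $q=n$ of
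\begin{equation}\label{eq:measure}
 \sigma_k(\kappa)=\frac{\ip X\nu^{p}}{|X|^{p+q}}\,
 \varphi\Big(\frac X{|X|}\Big).
\end{equation}
For $k=n$, Alexandrov \cite{A} found necessary and sufficient conditions on
the measure. Guan--Li \cite{GL} studied the $C^{1,1}$ regularity of his
solutions when the density has zeros. For $k<n$, following work of
Guan--Lin--Ma \cite{GLM} on convex solutions, Guan--Li--Li \cite{GLL} proved
that every smooth \emph{positive} density is attained by a unique $k$-convex
star-shaped hypersurface. Thus no condition like Alexandrov's is visible for
positive data. Our first aim is to find the condition that appears when
$\varphi$ is allowed to vanish.

The curvature estimate in \cite{GLL} depends on the particular way in which
$\nu$ enters the equation, and \cite[Remark 3.5]{GLL} asks for an estimate with
a general positive $f(X,\nu)$. This was obtained by Guan--Ren--Wang \cite{GRW}
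for $k=2$ and for convex solutions, and by Ren--Wang \cite{RW1,RW2} for
$k=n-1$ and $k=n-2$. Yan \cite{Yan} reached the range $k\ge n/2$ by means of a
concavity inequality; see also Yang \cite{Yang}. Ren--Wang--Yin \cite{RWY} then
settled the corresponding question for the Hessian equation
$\sigma_k(D^2v)=f(x,v,Dv)$ for all $k$. The constants in all these results
depend on $\inf f$.

For degenerate equations a natural hypothesis is $f^{1/(k-1)}\in C^{1,1}$. It
comes from the work of Guan--Trudinger--Wang \cite{GTW} on the
Monge--Amp\`ere equation, and Jiao--Jiao \cite{JJ} used it for Pogorelov
estimates with data independent of the gradient. Our second aim is a global
estimate that allows degeneracy and dependence on the normal at the same time.

\begin{theorem}\label{thm:estimate}
Let $2\le k\le n$, and let $g\in C^2(\R^{n+1}\times\Sn)$ satisfy
\begin{equation}\label{eq:structure}
 g\ge0,\qquad \|g\|_{C^2}\le K,\qquad |D_\nu g|+|D^2_\nu g|\le Kg .
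\end{equation}
Let $M$ be a smooth closed star-shaped hypersurface on which
$\kappa\in\Gamma_k$, $\ip X\nu\ge c_0>0$, $|X|\le C_0$, and
\[
 \sigma_k(\kappa)=g(X,\nu)^{k-1}.
\]
Then $\max_M|\kappa|\le C$, where $C$ depends only on $n,k,K,c_0,C_0$.
\end{theorem}

After a cutoff in $X$, the theorem applies to $f=\psi(X)f_0(X,\nu)$ with
$\psi\ge0$, $\psi^{1/(k-1)}\in C^2$, and an arbitrary positive $f_0\in C^2$.
The case $\psi=1$ is the estimate asked for in \cite{GLL}, including the range
$k<n/2$.

The existence criterion involves unbounded sets, which need not be smooth.

\begin{definition}\label{def:star}
Let $G\subset\R^{n+1}$ be open. An \emph{inner test surface} at
$Y\in\partial G$ is a level set $\{\zeta=0\}$, where $\zeta$ is smooth near
$Y$, $\zeta(Y)=0$, $D\zeta(Y)\ne0$, and $\{\zeta<0\}\subset G$ near $Y$. It is
oriented by $D\zeta/|D\zeta|$. The set $G$ is \emph{$k$-convex} if the
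principal curvatures of every inner test surface lie in $\overline\Gamma_k$ at
the point of contact. It is a \emph{star domain} if $0\in G$ and $tG\subset G$
for $0<t<1$.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $1\le k\le n$, $p\ge1$, $q>k$, and $m=\max\{k-1,1\}$. Let $\varphi\ge0$
satisfy $\varphi^{1/m}\in C^{1,1}(\Sn)$. The following are equivalent.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:measure} holds almost everywhere on some closed
$k$-convex star-shaped hypersurface with $\rho\in C^{1,1}(\Sn)$.
\item[(ii)] The only $k$-convex star domain containing
$\{t\theta:t>0,\ \varphi(\theta)>0\}$ is $\R^{n+1}$.
\end{enumerate}
The hypersurface in \textup{(i)} is unique.
\end{theorem}

This includes the curvature measure problem for every $1\le k<n$. For the mean
and scalar curvature measures it covers all nonnegative $C^{1,1}$ densities.
Solvability depends only on the set $\{\varphi>0\}$, and not on the size of
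$\varphi$ or on $p,q$. The next statement shows that for $k<n$ the condition is
more delicate than a hemisphere condition.

\begin{corollary}\label{cor:examples}
In the setting of Theorem~\ref{thm:criterion}, the following hold.
\begin{enumerate}
\item[(a)] There is $c_n>0$ such that a solution exists whenever
$|\{\varphi=0\}|<c_n$.
\item[(b)] If $k=n$, a solution exists if and only if $\{\varphi>0\}$ lies in
no closed hemisphere.
\item[(c)] If $k<n$ and $\varphi$ vanishes outside two antipodal caps of radius
$\arctan\sqrt{(n-k)/k}$, there is no solution.
\item[(d)] If $n>2k+2$, there is a smooth $\varphi$, positive on a dense open
set, for which there is no solution.
\end{enumerate}
\end{corollary}

These results have two limitations. We treat regular densities, not arbitrary
measures. Also, \eqref{eq:structure} requires the zero set of $f$ to be
independent of $\nu$. We recall that Qiu and Suo have considered degenerate
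curvature measure equations. We have not been able to consult their work, and
we claim no novelty for the $C^1$ and $C^2$ bounds for \eqref{eq:measure} with
$p=1$ once $\rho$ is bounded below.

The proof of Theorem~\ref{thm:estimate} distinguishes two regions according to
the size of $\kappa_{\min}/\kappa_{\max}$. We take this division, the form of
the test function, and its linearization from Ren--Wang--Yin \cite{RWY}. In the
semiconvex region we use a concavity inequality of Dong--Xu--Zhang \cite{DXZ},
and a modified support function absorbs the errors caused by degeneracy. In the
nonconvex region, \cite{RWY} relies on a monotonicity formula for Euclidean
Hessians. We prove instead that every blow-up limit is a cylinder with at least
$n-k+1$ flat directions. The proof applies a gradient estimate of Korevaar's
type \cite{Kor} in all directions of the recession cone, in the spirit of
Caffarelli's cones of monotonicity \cite{Caf}. For Liouville theorems for
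degenerate Hessian equations, see \cite{FMW}. The components of the normal
along the flat directions then give a barrier that excludes the nonconvex
region.

Section~\ref{sec:prelim} contains the algebraic and differential inequalities
that we need. Sections~\ref{sec:semi} and~\ref{sec:nonconvex} treat the two
regions and prove Theorem~\ref{thm:estimate}. Theorem~\ref{thm:criterion} and
Corollary~\ref{cor:examples} are proved in Section~\ref{sec:appl}.

\section{Preliminaries and the Linearized Operator}\label{sec:prelim}

Let $h$ be the second fundamental form and $e_1,\dots,e_n$ a principal frame,
with $\kappa_1\ge\dots\ge\kappa_n$. A vertical bar indicates deleted entries.
We write
\[
 H=\sigma_1(\kappa),\quad F^{ii}=\sigma_{k-1}(\kappa|i),\quad
 \cF=\sum_iF^{ii}=(n-k+1)\sigma_{k-1},\quad E=\sum_iF^{ii}\kappa_i^2 .
\]
On $\Gamma_k$ the function $\sigma_k^{1/k}$ is increasing and concave, also as
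a function of a symmetric matrix, and $(\kappa|i)\in\Gamma_{k-1}$; see
\cite{CNS}.

\begin{proposition}\label{prop:algebra}
\begin{enumerate}
\item If $\kappa\in\Gamma_k$ and $\kappa_i<0$, then $F^{ii}\ge\sigma_{k-1}$ and
$F^{ii}\ge|\kappa_i|^{k-1}$.
\item If $\kappa\in\Gamma_k$ and $k\ge2$, then
\[
 |\kappa_i|\le H\le n\kappa_1,\qquad E\ge\frac knH\sigma_k,\qquad
 \sigma_{k-1}\ge c(n,k)\,\sigma_k^{\frac{k-2}{k-1}}H^{\frac1{k-1}} .
\]
\item Let $k\ge2$, $\kappa\in\overline\Gamma_k$, $\sigma_k(\kappa)=0$, and
$\kappa_n<0$. Then $\kappa$ has at least $k$ nonzero entries, and $F^{ii}>0$
for every $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows by iterating
$\sigma_j(\kappa|i)=\sigma_j+|\kappa_i|\sigma_{j-1}(\kappa|i)$. Part (2)
follows from $|\kappa|^2=H^2-2\sigma_2$, from $E=H\sigma_k-(k+1)\sigma_{k+1}$,
and from the Newton--Maclaurin inequalities.

In (3), if fewer than $k$ entries were nonzero, then $\sigma_j(\kappa)\ge0$ for
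all $j\le n$, which forces $\kappa_n\ge0$. If $F^{ii}=0$, then also
$\sigma_k(\kappa|i)=0$. When two consecutive coefficients of a real-rooted
polynomial vanish, so do all those of lower order. Hence $(\kappa|i)$ has at
most $k-2$ nonzero entries, a contradiction.
\end{proof}

We use the following concavity inequality.

\begin{lemma}[{Dong--Xu--Zhang \cite[Lemma 3.1]{DXZ}}]\label{lem:DXZ}
Let $2\le k\le n$. There are $\delta\in(0,1/2]$ and $K_0$, depending only on
$n,k$, with the following property. If $\kappa\in\Gamma_k$,
$\kappa_n\ge-\delta\kappa_1$, and $\kappa_1>K_0\sigma_k^{1/k}$, then for all
$\xi\in\R^n$,
\[
 -\sum_{i\ne j}\sigma_{k-2}(\kappa|ij)\xi_i\xi_j
 +\frac2{\sigma_k}\Big(\sum_iF^{ii}\xi_i\Big)^2
 +\frac{2}{(1+2\delta)\kappa_1}\sum_{i>1}F^{ii}\xi_i^2
 \ge\frac{F^{11}\xi_1^2}{\kappa_1}.
\]
\end{lemma}

For $k=n$ this is elementary, since the first two terms add up to at least
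$\sigma_n\sum_i\xi_i^2/\kappa_i^2$.

Until the end of Section~\ref{sec:nonconvex}, $M$ and $g$ are as in
Theorem~\ref{thm:estimate}, and $f=g^{k-1}$. Note that $g>0$ along $M$. The
constants $c,C$ depend only on $n,k,K,c_0,C_0$ unless we say otherwise. Since
$g\ge0$ on all of $\R^{n+1}\times\Sn$, we have $|D_Xg|^2\le Cg$. Therefore
\begin{equation}\label{eq:fbounds}
\begin{gathered}
 f+|D_Xf|+|D_X^2f|+|D_XD_\nu f|+\frac{|D_Xf|^2}{f}\le Cg^{k-2},\\
 |D_\nu f|+|D_\nu^2f|\le Cf .
\end{gathered}
\end{equation}
Regard $b=D_\nu f$ as a tangent field on $M$, and put
\[
 \cL=F^{ij}\nabla_i\nabla_j-b\cdot\nabla,\qquad u=\ip X\nu,\qquad
 U=u-\frac{c_0}{2C_0^2}|X|^2 .
\]
Then $c_0/2\le U\le u\le C_0$.

\begin{lemma}\label{lem:linear}
Let $a=\max\{\kappa_1,1\}$, and let $e\in\R^{n+1}$ be a constant vector. Then
\begin{align}
 \cL\ip\nu e&=D_Xf(e^\top)-E\ip\nu e,\label{eq:Lnu}\\
 \cL U&=-Eu-\frac{c_0}{C_0^2}\cF+O(g^{k-2}),\label{eq:LU}\\
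 |\nabla f|^2/f&\le C(fa^2+g^{k-2}),\label{eq:gradf}\\
 (\cL h)_{ii}&\ge-\sigma_k''(\nabla_ih,\nabla_ih)-E\kappa_i
   -C(fa^2+g^{k-2}a),\label{eq:Lh}\\
 (\cL h)_{ii}&\ge-E\kappa_i-C(fa^2+g^{k-2}a).\label{eq:Lh2}
\end{align}
\end{lemma}

\begin{proof}
We have $\nabla_lf=D_Xf(e_l)+\kappa_lb_l$, which gives \eqref{eq:gradf}. The
Weingarten and Codazzi equations give
\begin{equation}\label{eq:standard}
\begin{gathered}
 F^{ij}\nabla_i\nabla_j\nu=\nabla f-E\nu,\qquad
 F^{ij}\nabla_i\nabla_ju=kf+\ip{\nabla f}{X}-Eu,\\
 F^{ij}\nabla_i\nabla_j\tfrac12|X|^2=\cF-kuf .
\end{gathered}
\end{equation}
In the first two formulas, the terms containing $\kappa_lb_l$ are cancelled by
the drift of $\cL$. This proves \eqref{eq:Lnu} and \eqref{eq:LU}.

Differentiating the equation twice and commuting derivatives, we obtain
\[
 \sum_lF^{ll}h_{ii;ll}=\nabla_i\nabla_if-\sigma_k''(\nabla_ih,\nabla_ih)
 +kf\kappa_i^2-E\kappa_i .
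\]
By \eqref{eq:fbounds},
$\nabla_i\nabla_if=\sum_lb_lh_{ii;l}+O(fa^2+g^{k-2}a)$, and \eqref{eq:Lh}
follows. The concavity of $\log\sigma_k$ gives
$\sigma_k''(\nabla_ih,\nabla_ih)\le|\nabla f|^2/f$, which yields
\eqref{eq:Lh2}.
\end{proof}

\section{The Test Function: the Semiconvex Region}\label{sec:semi}

We first keep track of the powers of $g$ in the Jacobi-type inequality for
$\log\kappa_1$.

\begin{lemma}\label{lem:jacobi}
Suppose that $\kappa_n\ge-\delta\kappa_1$ and
$a=\kappa_1>\max\{1,K_0f^{1/k}\}$ at $z\in M$. If a smooth function $\vartheta$
touches $\kappa_1$ from above at $z$, then at $z$
\[
 \cL\log\vartheta\ge-E-C(fa+g^{k-2}).
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the multiplicity of $\kappa_1$ at $z$. By
\cite[Lemma 5]{BCD}, we have $\vartheta_l=h_{11;l}$, $h_{1i;l}=0$ for
$1<i\le\mu$, and
\[
 \vartheta_{ll}\ge h_{11;ll}+2\sum_{i>\mu}\frac{h_{1i;l}^2}{a-\kappa_i}
 \ge h_{11;ll}+\frac2D\sum_{i>1}h_{1i;l}^2,\qquad D=(1+2\delta)a .
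\]
Set $\xi_i=h_{ii;1}$. The formula for the second derivative of $\sigma_k$ gives
\[
 -\sigma_k''(\nabla_1h,\nabla_1h)\ge-\sum_{i\ne j}\sigma_{k-2}(\kappa|ij)\xi_i\xi_j
 +2\sum_{i>1}\sigma_{k-2}(\kappa|1i)\vartheta_i^2 .
\]
Multiply the inequality for $\vartheta_{ll}$ by $F^{ll}$, sum over $l$, and
keep the squares with $l=i$ and with $l=1$. With \eqref{eq:Lh} this gives
\begin{align*}
 \cL\vartheta\ge{}&-\sum_{i\ne j}\sigma_{k-2}(\kappa|ij)\xi_i\xi_j
 +\frac2D\sum_{i>1}F^{ii}\xi_i^2\\
 &+\sum_{i>1}\Big(\frac{2F^{11}}D+2\sigma_{k-2}(\kappa|1i)\Big)\vartheta_i^2
 -Ea-C(fa^2+g^{k-2}a).
\end{align*}
By Lemma~\ref{lem:DXZ}, the first line is at least
$F^{11}\vartheta_1^2/a-2|\nabla f|^2/f$. We have
$F^{ii}=F^{11}+(a-\kappa_i)\sigma_{k-2}(\kappa|1i)$ and
$a-\kappa_i\le D\le2a$. Hence the coefficient of $\vartheta_i^2$ is at least
$F^{ii}/a$. The lemma now follows from \eqref{eq:gradf}.
\end{proof}

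Let $\Lambda=\max_M\kappa_1$. For a constant $N\ge2$, consider
\begin{equation}\label{eq:test}
 Q=\frac{\kappa_1^2}{\Lambda U^{2N}}+\varepsilon H,\qquad
 \varepsilon=\frac1{2nC_0^{2N}} .
\end{equation}

\begin{proposition}\label{prop:locate}
There are $N$, $\Lambda_0$, and $d>0$, depending only on $n,k,K,c_0,C_0$, such
that if $\Lambda\ge\Lambda_0$, then $\kappa_n(z)\le-2d\Lambda$ at every maximum
point $z$ of $Q$.
\end{proposition}

\begin{proof}
At a point where $\kappa_1=\Lambda$ we have $Q\ge2n\varepsilon\Lambda$. Hence
\begin{equation}\label{eq:gap}
 Q(z)-\varepsilon H\ge n\varepsilon\Lambda\quad\text{on }M .
\end{equation}
In particular $a=\kappa_1(z)\ge c_N\Lambda$, where $c_N>0$ also depends on $N$.
It therefore suffices to exclude $\kappa_n(z)\ge-\delta a$.

Assume this inequality. The smooth function
\[
 \vartheta=U^N\sqrt{\Lambda(Q(z)-\varepsilon H)}
\]
touches $\kappa_1$ from above at $z$. By the concavity of the logarithm,
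\eqref{eq:LU}, \eqref{eq:Lh2}, and \eqref{eq:gap},
\begin{align*}
 \cL\log\vartheta&\le\frac{N\cL U}U-\frac{\varepsilon\cL H}{2(Q(z)-\varepsilon H)}\\
 &\le-NE-cN\cF+CNg^{k-2}+\tfrac12E+Cfa ,
\end{align*}
with $c,C$ independent of $N$. Comparing with Lemma~\ref{lem:jacobi} and using
Proposition~\ref{prop:algebra}(2), we find
\[
 \Big(N-\frac32\Big)\frac kn\,fa+cNg^{k-2}a^{\frac1{k-1}}\le Cfa+CNg^{k-2}.
\]
Fix $N$ so that the first term on the left dominates $Cfa$. We may then divide
by $g^{k-2}>0$ to obtain $a\le C$. This is impossible when $\Lambda$ is large.
\end{proof}

For $k=n$ all curvatures are positive, so Theorem~\ref{thm:estimate} is already
proved in that case.

\section{Blow-up and Splitting: the Nonconvex Region}\label{sec:nonconvex}

Suppose that Theorem~\ref{thm:estimate} fails. Then there are $M_j$ and $g_j$
satisfying its hypotheses with the same constants, and with
$\Lambda_j\to\infty$. Let $z_j$ be a maximum point of \eqref{eq:test}, and set
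\[
 \Sigma_j=\Lambda_j(M_j-z_j).
\]
In this section $\kappa$, $f$, $b$, and $\cL$ refer to $\Sigma_j$. We have
$|\kappa_i|\le n$. By scaling,
\begin{equation}\label{eq:small}
 f+|D_Xf|+|b|\longrightarrow0\quad\text{uniformly on }\Sigma_j .
\end{equation}
Property \eqref{eq:small} is preserved by any further dilation that is
independent of $j$.

Pass to a subsequence with $-z_j/|z_j|\to e_0$. The radial functions of $M_j$
are uniformly Lipschitz and bounded below. So in a neighborhood of $z_j$ of
fixed size, $M_j$ is a uniformly Lipschitz graph in the direction $e_0$. Since
the curvatures of $\Sigma_j$ are bounded, a subsequence converges in
$C^1_{\rm loc}$ to an entire Lipschitz graph $\Sigma\ni0$ over $e_0^\perp$. The
enclosed domains converge to the open epigraph $\Omega$ of $\Sigma$.

\subsection{The Recession Cone and a Gradient Estimate}

Define the closed convex cone
\[
 \cC=\{e\in\R^{n+1}:\ip e\nu\le0\text{ on }\Sigma\}.
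\]
Its interior consists of the vectors $e$ with $\sup_\Sigma\ip e\nu<0$, and it
contains $e_0$. A line with direction $e\in\inte\cC$ can cross $\Sigma$ only
inwards. It follows that $\cC\subset\overline\Omega$ and
$(-\cC)\cap\Omega=\emptyset$. Thus every such line crosses $\Sigma$ exactly
once, and $\Sigma$ is an entire $C^1$ graph over $e^\perp$.

The constant in the next lemma does not deteriorate as $e$ approaches
$\partial\cC$.

\begin{lemma}\label{lem:korevaar}
Let $e\in\inte\cC$ be a unit vector, and let $X_0\in\Sigma$ and $R,\eta>0$. If
$B_{2\eta R}(X_0+Re)\subset\Omega$, then
\[
 -\ip e{\nu(X_0)}\ge c(n,\eta)>0 .
\]
\end{lemma}

\begin{proof}
After a translation and a dilation, $X_0=0$ and $R=1$. Write $X=y+x_0e$ with
$y\perp e$. For large $j$, the hypersurface $\Sigma_j$ contains a graph over
$\{|y|\le\eta\}$, and these graphs converge in $C^1$ to the corresponding part
of $\Sigma$. On them $x_0<1$, and $w=-\ip e\nu$ has a positive lower bound
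independent of $j$. Put
\[
 \phi=1-\frac{|y|^2}{\eta^2}+\frac{x_0-1}2,\qquad \Theta=\exp(A\phi)-1,
\]
with $A=A(n,\eta)\ge1$ to be chosen. Then $\phi\le1$ on the graph, $\phi<0$ on
its boundary, and $\phi\ge1/3$ over $y=0$. So $\Theta/w$ has a positive
interior maximum $\mu_j$, and the sequence $\mu_j$ is bounded.

At the maximum point, write $\epsilon_i=\ip e{e_i}$. Then
\begin{equation}\label{eq:korcrit}
 A\exp(A\phi)\,\phi_i=-\mu_j\kappa_i\epsilon_i,\qquad
 \cL\Theta\le\mu_j\cL w\le o(1),
\end{equation}
where the last inequality uses \eqref{eq:Lnu} and \eqref{eq:small}. Moreover,
\[
 \sum_i\epsilon_i\phi_i=\frac12+w\ip{D\phi}\nu .
\]
Choose $w_0=w_0(\eta)>0$ so that this is at least $1/4$ whenever $w\le w_0$.

Suppose that $w\le w_0$ at the maximum point. Then
$\epsilon_i\phi_i\ge1/(4n)$ for some $i$. For this index $|\phi_i|\ge1/(4n)$,
and \eqref{eq:korcrit} gives $\kappa_i\le-1/(4n\mu_j)$. By
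Proposition~\ref{prop:algebra}(1), $\cF\le nF^{ii}$, and $F^{ii}$ has a
positive lower bound independent of $j$. Since
$\cL\phi\ge-2\eta^{-2}\cF-o(1)$, we obtain
\[
 \cL\Theta\ge A\exp(A\phi)\Big(\frac A{16n^2}-\frac{2n}{\eta^2}\Big)F^{ii}-o(1).
\]
Fix $A$ so that the bracket is at least $1$. This contradicts
\eqref{eq:korcrit} for large $j$.

Hence $w>w_0$ at the maximum point, and $\mu_j\le\exp(A)/w_0$. Evaluating
$\Theta/w$ over $y=0$ and letting $j\to\infty$ proves the lemma.
\end{proof}

\subsection{Splitting of the Limit}

\begin{proposition}\label{prop:split}
There is a linear subspace $V\subset\R^{n+1}$, with $\dim V\ge n-k+1$, that is
tangent to $\Sigma$ at every point.
\end{proposition}

\begin{proof}
Every vector in $V=\cC\cap(-\cC)$ is everywhere tangent to $\Sigma$. We bound
its dimension in two steps.

\medskip\noindent
\textbf{Step 1: The blow-down of $\Omega$ is $\cC$.}
Choose $R_l\to\infty$ so that the graphs $\Sigma/R_l$ converge locally
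uniformly to a Lipschitz graph. Let $\mathcal B$ be its closed epigraph. Then
$\cC\subset\mathcal B$ and $0\in\partial\mathcal B$.

Suppose that $te\in\partial\cC\cap\inte\mathcal B$, with $|e|=1$ and $t>0$.
Choose $\eta>0$ such that $\overline{B_{4\eta t}(te)}\subset\inte\mathcal B$.
Fix $X_0\in\Sigma$ and a unit vector $e'\in\inte\cC$ with $|e'-e|<\eta$. For
large $l$,
\[
 B_{2\eta tR_l}(X_0+tR_le')\subset\Omega .
\]
Lemma~\ref{lem:korevaar} gives $-\ip{e'}{\nu(X_0)}\ge c(n,\eta)$. Let
$e'\to e$. Since $X_0$ is arbitrary, we get $e\in\inte\cC$, a contradiction.

So the connected set $\inte\mathcal B$ contains $\inte\cC$ and does not meet
$\partial\cC$. Therefore $\mathcal B=\cC$.

\medskip\noindent
\textbf{Step 2: An exterior barrier.}
Suppose that $\dim V\le n-k$. The cone $\cC\cap V^\perp$ contains no line.
Hence there are orthogonal coordinates $X=(x_0,x',x'')$, with $x''\in V$ and
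with $x'$ of dimension at least $k$, such that $x_0\ge c_1|x'|$ on $\cC$ for
some $c_1>0$. Let
\[
 P=\tau\big(|x'|^2-\tau'|x''|^2\big)-x_0 .
\]
In $B_1$, the level sets of $P$ have principal curvatures
\[
 2\tau\big((1,\dots,1,-\tau',\dots,-\tau')+O(\tau^2)\big).
\]
Choose $\tau'>0$ small, and then $\tau\in(0,c_1)$ small. These curvatures then
lie in $\Gamma_k$ and satisfy $\sigma_k\ge c_2>0$.

We have $P(0)=0$ and $P<0$ on $\cC\cap\partial B_1$. Fix $l$ large, and then
take $j$ large. By Step 1, the maximum of $P$ over the part of $\overline{B_1}$
enclosed by $\Sigma_j/R_l$ is attained in $B_1$. Since $DP\ne0$, it is attained
on $\Sigma_j/R_l$. There a level set of $P$ touches $\Sigma_j/R_l$ from
outside, so $\sigma_k\ge c_2$ at that point of $\Sigma_j/R_l$. This contradicts
\eqref{eq:small}.
\end{proof}

\subsection{Excluding the Negative Curvature}

The convergence of $\Sigma_j$ is only in $C^1$, so
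Proposition~\ref{prop:split} does not directly contradict
Proposition~\ref{prop:locate}. One more use of the maximum principle is needed.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Transfer $U$ from $M_j$ to $\Sigma_j$ without changing its values. By
\eqref{eq:LU}, \eqref{eq:Lh2}, and scaling, on $\Sigma_j$ we have
\begin{equation}\label{eq:scaled}
 |\nabla U|+|\cL U|\le C,\qquad(\cL h)_{ii}\ge-C .
\end{equation}
The function $\widetilde Q=\kappa_1^2U^{-2N}+\varepsilon H$ attains its maximum
on $\Sigma_j$ at $0$, and $\kappa_n(0)\le-2d$. Set
$s=(\kappa_1U^{-2N})(0)\in(0,C]$ and
\[
 \psi=2s\kappa_1-s^2U^{2N}+\varepsilon(\kappa_1+\dots+\kappa_{n-1})
 -\widetilde Q(0).
\]
We have $2s\kappa_1-s^2U^{2N}\le\kappa_1^2U^{-2N}$, with equality at $0$.
Therefore
\begin{equation}\label{eq:psi}
 \psi\le-\varepsilon\kappa_n\le\varepsilon n,\qquad\psi(0)\ge2\varepsilon d .
\end{equation}

Let $\pi$ be the orthogonal projection onto $V$. For a constant $A>0$, consider
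\[
 \Psi=\psi+A|\pi\nu|^2-\varepsilon n|X|^2\quad\text{on }\Sigma_j\cap\overline{B_1}.
\]
By Proposition~\ref{prop:split}, $\pi\nu\to0$ uniformly on this set. So by
\eqref{eq:psi}, for large $j$ the function $\Psi$ has an interior maximum point
$y_j$, and $\kappa_n(y_j)\le-d$.

Extend a principal frame at $y_j$ by parallel transport along geodesics issuing
from $y_j$. Replace $\kappa_1$ in $\Psi$ by $h_{11}$, and
$\kappa_1+\dots+\kappa_{n-1}$ by $h_{11}+\dots+h_{n-1,n-1}$. The resulting
smooth function still has a maximum at $y_j$. Apply $\cL$ to it and use
\eqref{eq:scaled} and \eqref{eq:Lnu}. This gives
\begin{equation}\label{eq:final}
 0\ge-C+2A\sum_iF^{ii}\kappa_i^2|\pi e_i|^2-o(1),
\end{equation}
with $C$ independent of $A$.

Let $j\to\infty$ along a subsequence. The limiting curvatures satisfy
\[
 \kappa\in\overline\Gamma_k,\qquad\sigma_k(\kappa)=0,\qquad|\kappa_i|\le n,
 \qquad\kappa_n\le-d,
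\]
and the limiting frame spans a hyperplane containing $V$. By
Proposition~\ref{prop:algebra}(3), all $F^{ii}$ are positive and at most $n-k$
of the $\kappa_i$ vanish. Since $\dim V>n-k$, the sum in \eqref{eq:final} is
positive. The possible limiting curvatures and frames form a compact set, so
this sum has a positive lower bound independent of $A$. For large $A$ this
contradicts \eqref{eq:final}.
\end{proof}

\section{Application to the Curvature Measure Problem}\label{sec:appl}

In this section $k,p,q,m$ are as in Theorem~\ref{thm:criterion}, and
\[
 f(X,\nu)=\ip X\nu_+^{\,p}\,|X|^{-p-q}\varphi(X/|X|).
\]
For a star-shaped hypersurface put $\gamma=\log\rho$ and
$W=(1+|\nabla\gamma|^2)^{1/2}$, with derivatives taken on $\Sn$. Then
$u=\rho/W$, and the numbers $\rho\kappa_i$ are the eigenvalues of
\begin{equation}\label{eq:radial}
 W^{-1}(I-S\,\nabla^2\gamma\,S),\qquad S=(I+\nabla\gamma\otimes\nabla\gamma)^{-1/2}.
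\end{equation}
Equation \eqref{eq:measure} becomes
\begin{equation}\label{eq:radialeq}
 \sigma_k(\rho\kappa)=W^{-p}\rho^{k-q}\varphi .
\end{equation}

\subsection{Comparison, Necessity and Uniqueness}

Call a $k$-convex star domain $G$ a \emph{subsolution} if every inner test
surface satisfies $\sigma_k\ge f$ at the point of contact. By Bony's maximum
principle \cite{Bony}, the domain enclosed by a $C^{1,1}$ solution is a
subsolution.

Dilation gives a strict inequality only where $\varphi>0$. To handle the zero
set we use an exponential weight.

\begin{proposition}\label{prop:comparison}
Let $M=\partial\Omega$ be as in Theorem~\ref{thm:criterion}\textup{(i)}. Then
$\Omega\subset G$ for every subsolution $G$.
\end{proposition}

\begin{proof}
Otherwise there is a least $t_0>1$ with $\Omega\subset t_0G$, and $M$ meets
$\partial(t_0G)$. For $t>t_0$, the function
$d=\dist(\cdot,\R^{n+1}\setminus tG)$ is positive on $M$. Fix a constant $B$,
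to be chosen below, and consider
\[
 -\log d+\frac B2|X|^2\quad\text{on }M .
\]
This function is semiconvex in local graph coordinates, and its maximum tends
to infinity as $t\downarrow t_0$.

We apply Jensen's lemma \cite[Lemma A.3]{CIL}. After adding a smooth function
$\chi$ of arbitrarily small $C^2$ norm, we find a local maximum point $X_1$
arbitrarily close to the original one, at which $M$ is twice differentiable and
the equation holds. Thus $d\ge r$ on $M$ near $X_1$, with equality at $X_1$,
where
\[
 r(X)=d(X_1)\exp\Big(\frac B2(|X|^2-|X_1|^2)+\chi(X)-\chi(X_1)\Big).
\]
At $X_1$ we have $D^2r\ge(B-1)rI$ and $|Dr|=O(r)$. Also $r(X_1)\to0$ as
$t\downarrow t_0$. Here the constants in $O(\cdot)$ may depend on $B$.

Let $Y=X_1+r(X_1)\omega$, with $|\omega|=1$, be a nearest point of
$\partial(tG)$. The function $|Y-X|-r(X)$ has a local minimum on $M$ at $X_1$,
so $\omega^\top=-\nabla r$. Since $Y\notin\Omega$ and $\Omega$ satisfies an
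interior ball condition, $\omega=\nu(X_1)+O(r)$.

Consider the hypersurface $M'=\{X+r(X)\omega:X\in M\text{ near }X_1\}$. Its
normal at $Y$ is $\omega$. The points $X+\tau r(X)\omega$ with $0<\tau<1$ lie
in $tG$, and they fill the inner side of $M'$ near $Y$. The metric and second
fundamental form of $M'$ at $Y$, pulled back to $T_{X_1}M$, are
\[
 I-\nabla r\otimes\nabla r\qquad\text{and}\qquad\lambda h-D^2r,
 \qquad\lambda=\ip\nu\omega+D_\nu r=1+O(r).
\]
As $h$ is bounded, the principal curvatures $\kappa'$ of $M'$ at $Y$ satisfy
\[
 \kappa_i'\le\lambda\kappa_i(X_1)-(B-2)r
\]
for $t$ close to $t_0$.

Approximating $M'$ from inside by paraboloids gives
$\kappa'\in\overline\Gamma_k$ and $\sigma_k(\kappa')\ge t^{q-k}f(Y,\omega)$.
Since $\sigma_k^{1/k}$ is monotone and superadditive on $\overline\Gamma_k$,
\begin{equation}\label{eq:compare}
 \lambda f(X_1,\nu)^{1/k}\ge t_0^{(q-k)/k}f(Y,\omega)^{1/k}+(B-2)r .
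\end{equation}
The square root of a nonnegative $C^{1,1}$ function on $\Sn$ is Lipschitz, and
$m/k\ge1/2$. Hence $\varphi^{1/k}$ is Lipschitz. The other factor of $f$ is
continuous and positive near the normal bundle of $M$. Because $t_0>1$, it
follows that for $t$ close to $t_0$,
\[
 t_0^{(q-k)/k}f(Y,\omega)^{1/k}\ge\lambda f(X_1,\nu)^{1/k}-C_1r,
\]
with $C_1$ independent of $B$. Taking $B>C_1+2$ contradicts
\eqref{eq:compare}.
\end{proof}

\subsection{A Priori Estimates}

In the next two lemmas, $\varphi$ is smooth and positive, and $M$ is a smooth
star-shaped solution of \eqref{eq:measure} with $\kappa\in\Gamma_k$. Evaluating
\eqref{eq:radialeq} at the extrema of $\rho$ gives
\begin{equation}\label{eq:C0}
 \min\varphi\le\binom nk\rho^{q-k}\le\max\varphi .
\end{equation}
The lower bound has a local version.

\begin{lemma}\label{lem:lower}
Let $\mathcal D\subset\Sn$ be the open cap with center $\theta_0$ and radius
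$r<\pi/2$, and let $\eta=\ip\theta{\theta_0}-\cos r$. Then
\[
 \rho^{q-k}\ge c(n,k,p,q,r)\,\eta^p\inf_{\mathcal D}\varphi\quad\text{in }\mathcal D .
\]
\end{lemma}

\begin{proof}
Let $\beta=p/(q-k)$. The function $\gamma-\beta\log\eta$ has a minimum in
$\mathcal D$. At the minimum point,
\[
 \nabla\gamma=\beta\frac{\nabla\eta}\eta,\qquad
 \nabla^2\gamma\ge-\frac\beta\eta I-\frac1\beta\nabla\gamma\otimes\nabla\gamma .
\]
Thus $\eta W=(\eta^2+\beta^2|\nabla\eta|^2)^{1/2}$ lies between two positive
constants. By \eqref{eq:radial},
\[
 \rho\kappa_i\le W^{-1}(1+\beta/\eta+1/\beta)\le C .
\]
Now \eqref{eq:radialeq} gives $\rho^{q-k}\ge c\,\eta^p\varphi$ at this point.
This is the point where $\rho^{q-k}\eta^{-p}$ is smallest.
\end{proof}

The gradient estimate uses a test function of the type introduced in
\cite{GL,GLM}.

\begin{lemma}\label{lem:gradient}
If $\rho\ge\rho_0>0$, then $u\ge c>0$. The constant depends only on
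$n,k,p,q,\rho_0$ and $\|\varphi^{1/m}\|_{C^1}$.
\end{lemma}

\begin{proof}
Write $f=u^p\psi(X)$, where $\psi$ is homogeneous of degree $-p-q$, and let
$g=\varphi^{1/m}$. On $M$ we have $\psi\ge cg^m$ and $|D\psi|\le Cg^{m-1}$.
Consider a maximum point of $-\log u-A|X|^2/2$, with $A\ge1$. It suffices to
show that for a suitable $A$ we have $u^2\ge\rho_0^2/2$ at this point.

If not, then $|X^\top|^2\ge\rho_0^2/2$. The critical point equation reads
$\nabla u=-AuX^\top$, so $X^\top$ is a principal direction with curvature
$-Au<0$. By homogeneity,
\[
 \ip{\nabla f}X=-pAf|X^\top|^2-(p+q)f-u^{p+1}D_\nu\psi ,
\]
where $D_\nu\psi$ is the derivative of $\psi$ in the direction $\nu$. Since
$q>k$, formula \eqref{eq:standard} gives
$F^{ij}\nabla_i\nabla_ju\le u^{p+1}|D\psi|$. The second derivative test and
Proposition~\ref{prop:algebra}(1) now yield
\[
 \Big(\frac{A^2\rho_0^2}2-nA\Big)\sigma_{k-1}\le Cu^pg^{m-1}.
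\]
If $k=1$, then $\sigma_0=1\ge cu^p$. If $k\ge2$, then $H\ge Au\ge cu^p$, and
Proposition~\ref{prop:algebra}(2) gives $\sigma_{k-1}\ge cu^pg^{k-2}$. In both
cases $\sigma_{k-1}\ge cu^pg^{m-1}$, with $c$ independent of $A$. This is a
contradiction for large $A$.
\end{proof}

Under the hypothesis of Lemma~\ref{lem:gradient}, we also obtain
\begin{equation}\label{eq:C2}
 \|\rho\|_{C^2(\Sn)}\le C\big(n,k,p,q,\rho_0,\|\varphi^{1/m}\|_{C^2}\big).
\end{equation}
For $k=1$ this follows from the De Giorgi--Nash and Schauder estimates for
quasilinear equations. For $k\ge2$, apply Theorem~\ref{thm:estimate} to
\[
 g(X,\nu)=\chi_1(|X|)\,\chi_2(\ip X\nu)^{\frac p{k-1}}\,
 |X|^{-\frac{p+q}{k-1}}\,\varphi(X/|X|)^{\frac1{k-1}} .
\]
Here $\chi_1\ge0$ is a cutoff with compact support in $(0,\infty)$, equal to
$1$ near the range of $\rho$. The function $\chi_2$ is smooth and positive, and
it is the identity near the range of $u$. Then \eqref{eq:structure} holds.

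In particular, \eqref{eq:measure} has a smooth solution with
$\kappa\in\Gamma_k$ for every smooth positive $\varphi$. To see this, use the
continuity method starting from a constant density. The linearization of
\eqref{eq:radialeq} in $\gamma$ is invertible by the maximum principle, since
$q>k$. Closedness follows from \eqref{eq:C0}, \eqref{eq:C2}, and the
Evans--Krylov and Schauder estimates.

\subsection{The Existence Criterion}

We say that closed sets $Z_j$ converge to $Z$ if
$\dist(\cdot,Z_j)\to\dist(\cdot,Z)$ locally uniformly.

\begin{lemma}\label{lem:stable}
Suppose that the closed sets $Z_j$ converge to $Z$, and that their complements
are smooth $k$-convex domains. Then the complement of $Z$ is $k$-convex. The
statement also holds locally.
\end{lemma}

\begin{proof}
Let $\{\zeta=0\}$ be an inner test surface at $Y$. The function
$\zeta+|X-Y|^4$ has a strict local minimum on $Z$ at $Y$. So it has local
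minima on $Z_j$ at points $Y_j\to Y$. Its level set through $Y_j$ is an inner
test surface for the complement of $Z_j$, and hence has curvatures in
$\overline\Gamma_k$ at $Y_j$. Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Uniqueness follows by applying Proposition~\ref{prop:comparison} in both
directions.

Assume (i). Let $G$ be a $k$-convex star domain containing the cone over
$\{\varphi>0\}$. Then $\varphi(Y/|Y|)=0$ for all $Y\in\partial G$, so $\tau G$
is a subsolution for every $\tau>0$. By Proposition~\ref{prop:comparison},
$\Omega\subset\tau G$ for every $\tau>0$. Hence $G=\R^{n+1}$, which is (ii).

Assume (ii). Choose smooth positive functions $g_j\to\varphi^{1/m}$ that are
bounded in $C^2$. Let $M_j=\partial\Omega_j$ be the smooth solution with
density $g_j^m$, and let $\rho_j$ be its radial function. We claim that
\begin{equation}\label{eq:claim}
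 \liminf_{j\to\infty}\ \min\rho_j>0 .
\end{equation}
Suppose instead that $r_j=\min\rho_j\to0$ along a subsequence. After passing to
a further subsequence, the sets $Z_j=\R^{n+1}\setminus r_j^{-1}\Omega_j$
converge to a closed set $Z$ with $\dist(0,Z)=1$. The complement $G$ of $Z$ is
a star domain, and it is $k$-convex by Lemma~\ref{lem:stable}. By
Lemma~\ref{lem:lower}, $\rho_j/r_j\to\infty$ locally uniformly on
$\{\varphi>0\}$. So $G$ contains the cone over $\{\varphi>0\}$, although
$G\ne\R^{n+1}$. This contradicts (ii) and proves \eqref{eq:claim}.

By \eqref{eq:C2}, a subsequence of $\rho_j$ converges in $C^1$ to a positive
function $\rho\in C^{1,1}$. By the stability of viscosity solutions, at each
point where $\rho$ is twice differentiable we have
$\kappa\in\overline\Gamma_k$ and $\sigma_k\ge f$, with equality if
$\kappa\in\Gamma_k$. If $\kappa\in\partial\Gamma_k$, then $\sigma_k=0\le f$,
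and equality holds again. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(a) It suffices to prove \eqref{eq:claim}. Let $\gamma=\log\rho_j$. Since $M_j$
is mean convex, \eqref{eq:radial} gives
$\operatorname{div}(\nabla\gamma/W)\le n/W$. Put
\[
 y(t)=\int_{\Sn}(t-\gamma)_+,\qquad A(t)=|\{\gamma<t\}|,
\]
so that $y'=A$ almost everywhere. Testing the inequality with $(t-\gamma)_+$
gives
\[
 \int_{\{\gamma<t\}}|\nabla\gamma|\le A+ny .
\]
If $A\le|\Sn|/2$, the Sobolev inequality on $\Sn$ yields
$y\le CA^{1/n}(A+ny)$. Choose $c_n$ so small that $y\le2CA^{1+1/n}$ whenever
$A\le c_n$.

If $|\{\varphi=0\}|<c_n$, Lemma~\ref{lem:lower} provides $t_0$ such that
$A(t_0)\le c_n$ for all large $j$. Then $(y^{1/(n+1)})'\ge c(n)$ on
$(\min\gamma,t_0)$, while $y(t_0)\le C(n)$. Hence $\min\gamma\ge t_0-C(n)$.

\smallskip
(b) If $\ip\theta e\le0$ on $\{\varphi>0\}$ for a unit vector $e$, then the
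half-space $\{\ip Xe<1\}$ violates (ii). Conversely, suppose that
\eqref{eq:claim} fails. The set $G$ constructed above is a limit of convex
sets, and it is not the whole space. So it lies in a half-space, and
$\{\varphi>0\}$ lies in a closed hemisphere.

\smallskip
(c) Let $\tau=(n-k)/k$. For $X=(x',x_{n+1})$, consider the star domain
\[
 G=\{|x'|^2<1+\tau x_{n+1}^2\}.
\]
It contains the cone over the two caps. The principal curvatures of
$\partial G$ are a positive multiple of $(1,\dots,1,\mu)$ with $\mu\ge-\tau$,
and this vector lies in $\overline\Gamma_k$. So (ii) fails.

\smallskip
(d) For $\xi\in\Sn$, let $X'$ be the component of $X$ orthogonal to $\xi$, and
set
\[
 \zeta_\xi(X)=|X|^2\Big(C+\log\frac{|X'|}{|X|}\Big).
\]
The eigenvalues of $|X'|^2D^2\log|X'|$ are $(1,\dots,1,-1,0)$, with $n-1$ ones.
They lie in the cone $\Gamma_{k+1}$ of $\R^{n+1}$, because $n>2(k+1)$. Near the
axis $\R\xi$ this term dominates the other terms of $D^2\zeta_\xi$, apart from
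the positive term $2CI$. Away from the axis, $2CI$ dominates when $C$ is large.
So for large $C$, the function $\zeta_\xi$ is upper semicontinuous and
$(k+1)$-convex on $\R^{n+1}\setminus\{0\}$, and it has positive mean on $\Sn$.

Take a dense sequence $\xi_i$ in $\Sn$, and let
$\zeta=\sum_i2^{-i}\zeta_{\xi_i}$, with $\zeta(0)=0$. This function is upper
semicontinuous, homogeneous of degree two, $(k+1)$-convex away from the origin,
and positive somewhere. Thus $G=\{\zeta<1\}$ is a star domain different from
$\R^{n+1}$.

Near $\partial G$, the mollifications of $\zeta$ are $(k+1)$-convex and
decrease to $\zeta$. Their regular level sets are $k$-convex. Taking regular
values that increase to $1$ and applying Lemma~\ref{lem:stable}, we see that
$G$ is $k$-convex. Finally, $G$ contains the cone over the dense open set
$\{\zeta<0\}\cap\Sn$. Let $\varphi$ be the $m$-th power of a smooth nonnegative
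function that is positive exactly on this set. Then (ii) fails.
\end{proof}

\end{document}
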